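\documentclass[reqno,10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,a4wide}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{{\mathbb T^d}}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\Haus}{\mathcal H^{d-1}}
\newcommand{\calI}{\mathcal I}
\newcommand{\calE}{\mathcal E}
\newcommand{\calV}{\mathcal V}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfs}{\mathsf s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{property}[theorem]{Property}
\newtheorem{problem}[theorem]{Problem}
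\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Surface diffusion and the degenerate Cahn--Hilliard equation]{Surface diffusion as the limit of the degenerate Cahn--Hilliard equation and of Weighted Energy-Dissipation minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the Cahn--Hilliard equation with degenerate mobility converge to motion by surface diffusion, $V=\Delta_\Sigma H$, in every dimension and for as long as the latter has a smooth solution. This justifies the formal asymptotics of Cahn, Elliott, and Novick-Cohen (1996). The result covers the logarithmic potential at vanishing temperature, its deep quench limit, and the quartic potential with biquadratic mobility. It comes with a rate and assumes no convergence of the energies at positive times. The proof rests on a weak formulation of surface diffusion that does not involve the curvature. For this formulation we prove global existence from every set of finite perimeter, by the Weighted Energy-Dissipation principle, and weak--strong uniqueness in every dimension.
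\end{abstract}

\maketitle

\section{Introduction}

The gradient flow of an energy $\phi$ can be constructed by minimizing, over whole trajectories, the \emph{Weighted Energy-Dissipation} (WED) functional
\begin{equation}\label{wed-int}
\calI_\eps[u]=\int_0^\infty \rme^{-t/\eps}\Big(\frac12|u'|^2(t)+\frac1\eps\phi(u(t))\Big)\dd t
\end{equation}
and letting $\eps\downarrow0$. The idea goes back to the work of \textsc{Ilmanen} \cite{Ilm} on mean curvature flow. It was developed in Hilbert spaces by \textsc{Mielke \& Stefanelli} \cite{MS}, and \textsc{Rossi, Savar\'e, Segatti, \& Stefanelli} \cite{RSSS} showed that it produces curves of maximal slope \cite{AGS} in metric spaces; see also \cite{GQ} and the survey \cite{Ste}. As \eqref{wed-int} involves only the action of curves, the authors of \cite{RSSS} expressed the hope that the method would reach length structures that depend strongly on the geometry of the sublevels of $\phi$. Recent steps in this direction concern integral currents \cite{CKR}, anisotropic mean curvature flow \cite{ADMS}, and fourth order equations with nonlinear mobility \cite{MP}.

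This paper is about a basic length structure of this kind. A set $E_t$ with boundary $\Sigma_t$ moves by \emph{surface diffusion} if its outer normal velocity and its mean curvature are related by
\begin{equation}\label{sd}
V=\Delta_\Sigma H .
\end{equation}
This law is due to \textsc{Mullins} \cite{Mul}. It is the gradient flow of the perimeter $P$ when mass can only travel along the boundary: a tangential flux $J$ produces the velocity $V=-\dive_\Sigma J$ at the cost $\int_\Sigma|J|^2$, cf.\ \textsc{Taylor \& Cahn} \cite{TC}. Smooth solutions exist for a short time \cite{EMS}, but there is no comparison principle and embeddedness can be lost \cite{GI}. A minimizing movement scheme has been shown to converge to the smooth solution in three dimensions \cite{CFJK}. \textsc{Kroemer \& Laux} \cite{KL} proved a weak--strong uniqueness principle for evolving curves in the plane and, in higher dimension, for stationary solutions. We are not aware of a global existence theorem for weak solutions.

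The standard diffuse interface model for \eqref{sd} is the \emph{Cahn--Hilliard equation with degenerate mobility}
\begin{equation}\label{ch}
\partial_tu=\dive\Big(\frac{2W(u)}\delta\nabla w\Big),\qquad w=-\delta\Delta u+\frac1\delta F'(u),\qquad 0\le u\le1 .
\end{equation}
Here $\delta$ is the width of the interface, $W$ vanishes in the pure phases $0$ and $1$, and
\[
F=W+\theta S,\qquad S(u)=u\log u+(1-u)\log(1-u).
\]
Weak solutions were constructed by \textsc{Elliott \& Garcke} \cite{EG}, and the metric gradient flow structure was studied in \cite{LMS}. In 1996 \textsc{Cahn, Elliott, \& Novick-Cohen} \cite{CEN} derived \eqref{sd} from \eqref{ch} by matched asymptotic expansions, for $W$ proportional to $u(1-u)$ and a temperature $\theta$ that is either zero (the \emph{deep quench}) or a positive power of $\delta$. Later formal studies \cite{DD,LMSu} showed that the limit is sensitive to the way the mobility is matched with the potential. For constant mobility the limit is the Mullins--Sekerka flow, and this has long been a theorem \cite{ABC,Chen}. A conditional result for a mobility that degenerates in one phase, where the limit is the Hele-Shaw flow, is in \cite{KL2}. To our knowledge, the passage from \eqref{ch} to \eqref{sd} has remained unproved.

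\subsubsection*{\bf Main results.}
We work on the flat torus $\T$, $d\ge2$. Our main result is \textbf{Theorem \ref{th:ch}}, which we state here in a simplified form. We write $\phi_\delta(u)=\int(\frac\delta2|\nabla u|^2+\frac1\delta W(u))\dd x$.

\begin{theorem}\label{th:intro}
Let $(\bar E_t)_{t\in[0,T]}$ be a smooth solution of \eqref{sd}. Let $u_\delta$ be weak solutions of \eqref{ch}, either with $W=\frac{32}{\pi^2}u(1-u)$ and $\theta|\log\delta|\to0$, or with $W=18u^2(1-u)^2$ and $\theta=0$. If the initial data are well prepared, then, as $\delta\downarrow0$,
\[
u_\delta(t)\to\chi_{\bar E_t}\ \text{ in }L^1(\T),\qquad \phi_\delta(u_\delta(t))\to P(\bar E_t),\qquad\text{uniformly in }t\in[0,T].
\]
\end{theorem}

The numerical constants only normalize the surface tension. The same method gives a weak solution theory for \eqref{sd} itself. In \textbf{Theorem \ref{th:wed}} we show that almost minimizers of the WED functional of surface diffusion converge, from any set of finite perimeter and for all times, to a varifold solution. In \textbf{Theorem \ref{th:ws}} we show that, in every dimension, a varifold solution coincides with the smooth solution as long as the latter exists.

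Two limitations should be stated. The limit of \eqref{ch} is identified only up to the first singular time of \eqref{sd}. Beyond that time, we do not prove that varifold solutions are rectifiable or free of hidden boundaries.

\subsubsection*{\bf Surface diffusion without curvature.}
The dissipation of \eqref{sd} controls $\nabla_\Sigma H$ but not $H$: any collection of small disjoint balls is at rest. Likewise, the dissipation of \eqref{ch} gives no bound on $w$. The compactness methods used for other curvature flows start from such a bound.

We avoid $H$ by using only deformations $B=\dive\Omega$ with an \emph{antisymmetric} matrix field $\Omega$. Such a deformation moves $\Sigma$ exactly as the tangential flux $\Omega\nu$ does, $\nu$ being the outer normal. The relation $J=-\nabla_\Sigma H$ then becomes
\begin{equation}\label{key}
\int_\Sigma\nu\cdot DB\,\nu=\int_\Sigma J\cdot\Omega\nu\qquad\text{for all antisymmetric }\Omega .
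\end{equation}
This identity is linear in the varifold and in the flux, hence stable under weak limits. It is also what inner variations of the WED functional deliver.

To compare a weak solution with a smooth one we use a relative energy, as \textsc{Fischer, Hensel, Laux, \& Simon} \cite{FHLS,FLS} did for mean curvature flow and for the Allen--Cahn equation; see also \cite{HL} for varifolds, and \cite{Laux,KL} for divergence-free extensions of the velocity. The new point is that the velocity of the smooth flow has an explicit potential $\Omega$ for which the top order terms form a perfect square. No Poincar\'e inequality on the unknown surface is needed.

\subsubsection*{\bf Diffuse vs.\ sharp interfaces.}
Equation \eqref{ch} satisfies \eqref{key} approximately, but two further difficulties arise. First, its flux is not tangential. An entropy identity shows that the normal component vanishes weakly, and this is enough.

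Second, an incompressible deformation changes the thickness of the transition layer. This creates an error that is \emph{linear} in the defect of equipartition of the energy, while the relative energy is quadratic in it. We remove the error in three steps. Since every component of $\partial\bar E_t$ loses area, a tangential correction of $B$ makes the layer thicken everywhere, so that a one-sided estimate suffices. Where $|w|$ is large, the stress tensor shows that the layer carries no net oriented area, and all of its energy counts as relative energy. Where $|w|$ is moderate, a variation that sharpens the profile gives the required sign.

\subsubsection*{\bf Plan of the paper.}
\underline{Section \ref{s:setup}} introduces the notions of solution. In \underline{Section \ref{s:wed}} we define the WED functional, state the three theorems, and prove Theorem \ref{th:wed}. The relative energy inequality is established in \underline{Section \ref{s:rel}}, in a form that covers both sharp and diffuse interfaces, and yields Theorem \ref{th:ws}. In \underline{Section \ref{s:ch}} we pass to the limit as $\delta\downarrow0$ and prove Theorem \ref{th:ch}.

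\begin{notation}
The letters $c,C$ stand for positive constants that may change from line to line and never depend on $\eps$, $\delta$, or $\theta$. Integrals without a domain are over $\T$, and $\|\cdot\|$ is the norm of $L^2(\T)$. We use $(DB)_{ik}=\partial_kB_i$, $(Y\otimes Z)_{ik}=Y_iZ_k$, and $\rho=\rho(u)=u(1-u)$.
\end{notation}

\section{Setup and preliminary results}\label{s:setup}

\subsection{Antisymmetric potentials}
A \emph{potential} is a smooth field $\Omega$ of antisymmetric $d\times d$ matrices on $\T$, possibly depending on time. We always write $B=\dive\Omega$, that is, $B_i=\sum_k\partial_k\Omega_{ik}$. By antisymmetry,
\begin{equation}\label{pot1}
\dive B=0,\qquad B\cdot\nabla f=-\dive(\Omega\nabla f)\quad\text{for every function }f .
\end{equation}
Hence, for a set $E$ of finite perimeter with outer normal $\nu$ and for $f\in C^1(\T)$,
\begin{equation}\label{pot2}
\int_EB\cdot\nabla f\dd x=\int_{\partial^*E}\Omega\nu\cdot\nabla f\dd\Haus .
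\end{equation}
Suppose that $\Sigma=\partial E$ is smooth, with mean curvature $H=\dive_\Sigma\nu$. The field $\Omega\nu$ is tangential and $\dive_\Sigma B=-\nu\cdot DB\,\nu$. Thus \eqref{pot2} and $\int_\Sigma\dive_\Sigma B=\int_\Sigma HB\cdot\nu$ give
\begin{equation}\label{pot3}
B\cdot\nu=-\dive_\Sigma(\Omega\nu),\qquad \int_\Sigma\nu\cdot DB\,\nu\dd\Haus=-\int_\Sigma\nabla_\Sigma H\cdot\Omega\nu\dd\Haus .
\end{equation}
Every smooth tangential field $Y$ is of the form $\Omega\nu$: extend $Y\otimes\nu-\nu\otimes Y$. So, for a smooth surface and a tangential $J$, \eqref{key} is equivalent to $J=-\nabla_\Sigma H$.

\subsection{Smooth and varifold solutions}
A \emph{smooth solution} on $[0,T]$ is a smooth family of smooth open sets $\bar E_t\subset\T$, with boundaries $\bar\Sigma_t\ne\emptyset$ that need not be connected, satisfying \eqref{sd}. We denote by $\bar\chi_t$, $\bar\nu$, $\bar H$ the characteristic function, the outer normal, and the mean curvature.

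\begin{definition}[Varifold solution]\label{def:var}
Let $E_0\subset\T$ have finite perimeter. A \emph{varifold solution} starting from $E_0$ consists of a curve $\chi\in C([0,\infty);L^1(\T;\{0,1\}))$ with $\chi_0=\chi_{E_0}$, a measurable family $(\mu_t)_{t>0}$ of finite positive measures on $\T\times\Sp$, and a Borel flux $J(t,x,\nu)\in\R^d$ with $J\cdot\nu=0$, such that:
\begin{enumerate}[\rm(V1)]
\item for a.a.\ $t$ and all $Y\in C^1(\T;\R^d)$, $\ \int\chi_t\dive Y\dd x=\int Y\cdot\nu\dd\mu_t$;
\item the function $t\mapsto\mu_t(\T\times\Sp)+\int_0^t\!\int|J|^2\dd\mu_s\dd s$ is, outside a null set, nonincreasing and bounded by $P(E_0)$;
\item for all $t$ and all $\zeta\in C^1([0,t]\times\T)$,
\[
\Big[\int\chi\zeta\dd x\Big]_0^t=\int_0^t\Big(\int\chi\,\partial_t\zeta\dd x+\int J\cdot\nabla\zeta\dd\mu_s\Big)\dd s;
\]
\item for a.a.\ $t$ and all potentials $\Omega$, $\ \int\nu\cdot DB\,\nu\dd\mu_t=\int J\cdot\Omega\nu\dd\mu_t$.
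\end{enumerate}
\end{definition}

By \eqref{pot3}, if the sets evolve smoothly and $\mu_t$ is the unit density oriented varifold of their boundary, then (V3) and (V4) say precisely that \eqref{sd} holds.

\subsection{The degenerate Cahn--Hilliard equation}

\begin{property}[Standing assumptions]\label{ass}
The function $W\in C^2([0,1])$ satisfies
\[
W(0)=W(1)=0,\qquad W\ge c\rho^2,\qquad \int_0^1\sqrt{2W}\dd u=1 .
\]
Moreover, $0<\delta\le1/2$, and either $\theta=0$, or $\theta>0$ and $W=\frac{32}{\pi^2}\rho$. We set $\kappa:=\theta|\log\delta|$.
\end{property}

To a function $u$ with values in $[0,1]$ we attach
\begin{equation}\label{ab}
a:=-\sqrt\delta\,\nabla u,\qquad b:=\sqrt{2W(u)/\delta},\qquad v:=\psi(u),\quad\text{where }\psi(u):=\int_0^u\sqrt{2W}.
\end{equation}
Then $\phi_\delta(u)=\frac12\int(|a|^2+b^2)$ and $-\nabla v=b\,a$. The free energy is $\mathcal F(u):=\phi_\delta(u)+\frac\theta\delta\int S(u)$, and \eqref{ch} reads $\partial_tu+\dive(bJ)=0$ with $J=-b\nabla w$.

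\begin{definition}[Weak solution]\label{def:ch}
A \emph{weak solution} of \eqref{ch} is a pair $(u,J)$ with $0\le u\le1$,
\[
u\in C([0,\infty);L^2)\cap L^\infty(0,\infty;H^1)\cap L^2_{\rm loc}([0,\infty);H^2),\qquad J\in L^2((0,\infty)\times\T;\R^d),
\]
such that $\partial_tu+\dive(bJ)=0$ in distributions,
\begin{equation}\label{flux}
\int bJ\cdot Y=-\delta\int\Delta u\,\dive(b^2Y)-\frac1\delta\int_{\{0<u<1\}} b^2F''(u)\nabla u\cdot Y
\end{equation}
for a.a.\ $t$ and all $Y\in C^1(\T;\R^d)$, and $\mathcal F(u(t))+\int_0^t\|J\|^2\dd s\le\mathcal F(u(0))$ for all $t$.
\end{definition}

This is the formulation of \cite{EG}, supplemented with the energy inequality that their nondegenerate approximations pass on to the limit. Our result applies to every weak solution, however it is obtained.

We shall need the following functions of $u\in(0,1)$:
\begin{equation}\label{aux}
g:=u-\psi,\qquad \ell:=\int_{1/2}^u\frac1{\sqrt{2W}},\qquad h:=\sqrt{2W}\,\ell,\qquad \Xi:=2W\ell,\qquad K:=\frac{W'\ell}{\sqrt{2W}},
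\end{equation}
and the entropy $\Phi\ge0$, defined by $\Phi''=1/(2W)$ and $\Phi(\frac12)=\Phi'(\frac12)=0$. Note that
\begin{equation}\label{auxder}
h'=1+K,\qquad hW'=2WK,\qquad \Xi'=(1+2K)\sqrt{2W}.
\end{equation}

\begin{lemma}\label{l:elem}
Under Property \ref{ass},
\begin{equation}\label{elem}
|g|\le C\rho\le C\sqrt W,\quad |\ell|\le C(1+|\log\rho|),\quad |h|+|\Xi|+\ell^2\sqrt W\le CW^{2/5},\quad -\frac C\rho\le K\le C .
\end{equation}
If $\theta>0$, then moreover $K\le0$ and
\begin{equation}\label{elemlog}
\frac\theta\delta|S|\le C\kappa(b^2+b),\qquad \frac\theta\delta|hS'|\le C\kappa(|K|b^2+1).
\end{equation}
\end{lemma}

\begin{proof}
The first three bounds follow from $c\rho^2\le W\le C\rho$ and $g(0)=g(1)=0$. Near $u=0$ there are two cases. Either $W'(0)>0$ and $\ell$ is bounded, or $W'(0)=0<W''(0)$ and $|W'|\le C\sqrt W$. In both, $W'>0>\ell$ and $|K|\le C/\rho$ near $0$. The same applies near $1$.

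If $\theta>0$, then $W'$ is a positive multiple of $1-2u$, so $K\le0$, and $|K|b^2=|W'h|/\delta$. Where $\rho\ge\delta^4$ we have $|S|\le C|\log\delta|\,W$ and $|S'|\le C|\log\delta|\,|W'|$. Where $\rho<\delta^4$ we have $|S|/\sqrt W+|hS'|\le C\sqrt\rho\,(1+|\log\rho|)\le C\delta$. This gives \eqref{elemlog}.
\end{proof}

The next inequality is classical, cf.\ \cite{LV}.

\begin{lemma}\label{l:LV}
If $u\in H^2(\T)$ and $0\le u\le1$, then $\int_{\{0<u<1\}}|\nabla u|^4\rho^{-2}\le C\|\Delta u\|^2$.
\end{lemma}

\begin{proof}
For smooth $u\ge0$ and $\eta>0$, integrating the divergence of $|\nabla u|^2\nabla u/(u+\eta)$ gives
\[
\int\frac{|\nabla u|^4}{(u+\eta)^2}\le C\int\frac{|\nabla u|^2}{u+\eta}|D^2u| ,\qquad\text{whence}\qquad \int\frac{|\nabla u|^4}{(u+\eta)^2}\le C\|D^2u\|^2=C\|\Delta u\|^2 .
\]
We conclude by mollification and Fatou's lemma, and argue in the same way for $1-u$.
\end{proof}

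\section{The WED functional and the main results}\label{s:wed}

Let $E_0$ have finite perimeter. We call $(\chi,J)$ an \emph{admissible trajectory} if:
\begin{itemize}
\item $\chi_t$ is a characteristic function for every $t\ge0$, and $\chi_0=\chi_{E_0}$;
\item for a.a.\ $t$, $\chi_t\in BV(\T)$ with $-\nabla\chi_t=\nu|\nabla\chi_t|$, and the Borel field $J$ is orthogonal to $\nu$;
\item the functions $P(t):=|\nabla\chi_t|(\T)$ and $D(t):=\int|J|^2\dd|\nabla\chi_t|$ belong to $L^1_{\rm loc}([0,\infty))$;
\item (V3) holds with the measures $|\nabla\chi_s|$ in place of $\mu_s$.
\end{itemize}

\begin{problem}[The WED problem for surface diffusion]\label{prob}
Given $\eps\in(0,1)$, find an admissible trajectory $(\chi^\eps,J^\eps)$ such that
\begin{equation}\label{almost}
\calI_\eps[\chi^\eps,J^\eps]\le\inf\calI_\eps+\rme^{-1/\eps^2},\qquad\text{where}\quad \calI_\eps[\chi,J]:=\int_0^\infty\rme^{-t/\eps}\Big(\frac12D(t)+\frac1\eps P(t)\Big)\dd t .
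\end{equation}
\end{problem}

The constant trajectory gives $0\le\inf\calI_\eps\le P(E_0)$, so Problem \ref{prob} always has solutions. As in \cite{MS}, using almost minimizers spares us any discussion of lower semicontinuity, which can fail for kinetic terms of this type \cite{CKR}.

\begin{theorem}[Global existence]\label{th:wed}
Let $E_0\subset\T$ have finite perimeter and let $(\chi^\eps,J^\eps)$ solve Problem \ref{prob}. Every sequence $\eps_k\downarrow0$ has a subsequence along which $\chi^\eps\to\chi$ in $L^1_{\rm loc}([0,\infty);L^1(\T))$, where $(\chi,\mu,J)$ is a varifold solution starting from $E_0$.
\end{theorem}

\begin{theorem}[Weak--strong uniqueness]\label{th:ws}
Let $(\bar E_t)_{t\in[0,T]}$ be a smooth solution. There is a constant $C$ such that every varifold solution, starting from any $E_0$, satisfies
\[
\sup_{t\in[0,T]}\|\chi_t-\bar\chi_t\|_{L^1}^2\le C\big(\|\chi_0-\bar\chi_0\|_{L^1}+|P(E_0)-P(\bar E_0)|\big).
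\]
If $E_0=\bar E_0$, then for a.a.\ $t\in(0,T)$ the measure $\mu_t$ is the unit density oriented varifold of $\bar\Sigma_t$, and $J=-\nabla_{\bar\Sigma}\bar H$. In this case the whole family $\chi^\eps$ converges to $\bar\chi$ in $L^1((0,T)\times\T)$.
\end{theorem}

\begin{theorem}[Sharp interface limit]\label{th:ch}
Assume Property \ref{ass}. Let $(\bar E_t)_{t\in[0,T]}$ be a smooth solution and let $\Lambda>0$. There are $\kappa_0,C>0$, depending only on $W$, $\Lambda$, and the smooth solution, with the following property. If $\theta|\log\delta|\le\kappa_0$ and $(u,J)$ is a weak solution of \eqref{ch} whose initial datum satisfies
\begin{equation}\label{data}
\phi_\delta(u_0)+\delta^3\int\Phi(u_0)\le\Lambda,
\end{equation}
then for every $t\in[0,T]$
\begin{equation}\label{rate}
\|u(t)-\bar\chi_t\|_{L^1}^2+|\phi_\delta(u(t))-P(\bar E_t)|^2\le C\Big(\|u_0-\bar\chi_0\|_{L^1}+|\phi_\delta(u_0)-P(\bar E_0)|+\delta^{1/5}+\theta|\log\delta|\Big).
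\end{equation}
Along any family of such solutions for which the right-hand side tends to $0$, the fluxes $bJ$ converge to $-\nabla_{\bar\Sigma}\bar H\,\Haus\llcorner\bar\Sigma_t\dd t$, weakly$^*$ as measures on $[0,T]\times\T$.
\end{theorem}

\begin{remark}
In Theorem \ref{th:intro}, \emph{well prepared} means that \eqref{data} holds for some $\Lambda$ and that the first two terms on the right of \eqref{rate} vanish in the limit. The optimal profile $u_0=\ell^{-1}(-\sfs/\delta)$ is an example. Here $\sfs$ is the signed distance from $\bar\Sigma_0$, negative inside, and $\ell^{-1}$ is extended by $0$ and $1$ outside the range of $\ell$. For this datum the two terms are $O(\delta)$ and $\int\Phi(u_0)=O(1/\delta)$. We do not expect the exponent $1/5$ to be optimal.
\end{remark}

Theorems \ref{th:ws} and \ref{th:ch} are proved in Sections \ref{s:rel} and \ref{s:ch}. The rest of this section is devoted to Theorem \ref{th:wed}.

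\subsection{Inner variations}
Fix a solution $(\chi,J)=(\chi^\eps,J^\eps)$ of Problem \ref{prob}, so that $\calI_\eps[\chi,J]\le P(E_0)+1$. Let $I(\sigma)$, $0\le\sigma\le\eps/2$, be the value of $\calI_\eps$ along a family of admissible trajectories that equals $(\chi,J)$ for $\sigma=0$. If $|I''|\le C\eps^{-2}$, then \eqref{almost} and Taylor's formula at $\sigma=\rme^{-1/(2\eps^2)}$ give, for small $\eps$,
\begin{equation}\label{taylor}
I'(0)\ge-C\eps^{-2}\rme^{-1/(2\eps^2)} .
\end{equation}
The right-hand side tends to $0$ even after multiplication by $\eps^{-k}\rme^{T/\eps}$, for any fixed $k$ and $T$.

The first variation is in time. It is the counterpart of \cite[Prop.~3.7]{RSSS}.

\begin{lemma}\label{l:time}
As $\eps\downarrow0$, the integrals $\int_0^T(P+D)\dd t$ remain bounded for every $T$. For every nonnegative $\varphi\in C^1_c([0,\infty))$,
\begin{equation}\label{timevar}
\int_0^\infty\Big(\varphi D-\varphi'\big(P-\tfrac\eps2D\big)\Big)\dd t\le\varphi(0)P(E_0)+o(1).
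\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta(0)\ge0$ and $\|\zeta\|_{W^{1,\infty}(0,\infty)}\le1$. Consider the trajectory that rests at $E_0$ until time $\sigma\zeta(0)$ and equals $(\chi_t,J_t/(1+\sigma\zeta'(t)))$ at time $t+\sigma\zeta(t)$. It is admissible, and
\[
I(\sigma)=\big(1-\rme^{-\sigma\zeta(0)/\eps}\big)P(E_0)+\int_0^\infty\rme^{-(t+\sigma\zeta)/\eps}\Big(\frac D{2(1+\sigma\zeta')}+\frac{1+\sigma\zeta'}\eps P\Big)\dd t .
\]
Thus $|I''|\le C\eps^{-2}$, and \eqref{taylor} applies. Since $I'(0)$ is linear in $\zeta$, we may use any $\zeta$ with $\zeta(0)\ge0$ and $\|\zeta\|_{W^{1,\infty}}\le C\rme^{T/\eps}$, with an error $o(1)$. For $\zeta=\eps\rme^{t/\eps}\varphi$ we find
\[
I'(0)=\varphi(0)P(E_0)-\int_0^\infty\Big(\varphi D-\varphi'\big(P-\tfrac\eps2D\big)\Big)\dd t,
\]
which proves \eqref{timevar}.

We may also take $\varphi=\rme^{-t}$ on $[0,T]$ and $\varphi=\rme^{-T-(t-T)/\eps}$ afterwards, because then $\zeta$ is constant after $T$. As $\varphi\le-\varphi'\le\varphi/\eps$, we obtain $\int\varphi(P+\frac12D)\dd t\le P(E_0)+o(1)$.
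\end{proof}

\begin{lemma}\label{l:space}
For every potential $\tilde\Omega$ with compact support in $(0,\infty)\times\T$, and $\tilde B=\dive\tilde\Omega$,
\[
\lim_{\eps\downarrow0}\int_0^\infty\!\!\int\big(J\cdot\tilde\Omega\nu-\nu\cdot D\tilde B\,\nu\big)\dd|\nabla\chi_t|\dd t=0 .
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be a potential with compact support in $(0,\infty)\times\T$ and $\|\Omega\|_{C^4}\le1$. For fixed $t$, let $X_\sigma$ be the flow of the autonomous field $B(t,\cdot)$, and set $\chi^\sigma_t:=\chi_t\circ X_\sigma^{-1}$. The maps $X_\sigma$ preserve volume. Differentiating the flow equation in $t$ gives
\[
\partial_tX_\sigma\circ X_\sigma^{-1}=\int_0^\sigma\big(DX_\tau\,\partial_tB\big)\circ X_\tau^{-1}\dd\tau=\dive\Theta,\qquad \Theta:=\int_0^\sigma\big(DX_\tau\,\partial_t\Omega\,DX_\tau^{\top}\big)\circ X_\tau^{-1}\dd\tau .
\]
The second equality is checked by testing with a vector field and changing variables; the second derivatives of $X_\tau$ cancel by antisymmetry. Note that $\Theta$ is a potential.

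Put $n:=DX_\sigma^{-\top}\nu$. The map $X_\sigma$ sends the reduced boundary of $\chi_t$ to that of $\chi_t^\sigma$, with area factor $|n|$ and new normal $n/|n|$, see \cite[Prop.~17.1]{Mag}. Testing (V3) with $\zeta\circ X_\sigma$ and using \eqref{pot2} for $\Theta$, we see that $(\chi^\sigma,J^\sigma)$ satisfies (V3) with
\[
J^\sigma\circ X_\sigma:=\frac{DX_\sigma J+(\Theta\circ X_\sigma)n}{|n|}.
\]
This flux is orthogonal to $n$, so the trajectory is admissible. Its cost is
\[
I(\sigma)=\int_0^\infty\rme^{-t/\eps}\int\Big(\frac{|DX_\sigma J+(\Theta\circ X_\sigma)n|^2}{2|n|}+\frac{|n|}\eps\Big)\dd|\nabla\chi_t|\dd t .
\]
Hence $|I''|\le C$. Since $|n|=1-\sigma\,\nu\cdot DB\,\nu+O(\sigma^2)$,
\[
I'(0)=\int_0^\infty\rme^{-t/\eps}\int\Big(J\cdot\partial_t\Omega\,\nu+J\cdot DB\,J+\big(\tfrac12|J|^2-\tfrac1\eps\big)\nu\cdot DB\,\nu\Big)\dd|\nabla\chi_t|\dd t .
\]
By \eqref{taylor} and linearity, this expression tends to $0$ for $\Omega=\pm\eps\rme^{t/\eps}\tilde\Omega$. For the positive sign it differs from the integral in the statement by at most $C\eps\int_0^T(P+D)\dd t$, where $T$ bounds the support of $\tilde\Omega$. We conclude by Lemma \ref{l:time}.
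\end{proof}

\subsection{Proof of Theorem \ref{th:wed}}
Let $\mu^\eps$ be the image of $|\nabla\chi_t^\eps|\dd t$ under $(t,x)\mapsto(t,x,\nu^\eps(t,x))$. By Lemma \ref{l:time}, $\mu^\eps$ and $|J^\eps|^2\mu^\eps$ are locally bounded on $[0,\infty)\times\T\times\Sp$. Along a subsequence, $\mu^\eps\rightharpoonup\mu$ and $J^\eps\mu^\eps\rightharpoonup J\mu$ locally weakly$^*$, and $\int\varphi|J|^2\dd\mu\le\liminf\int\varphi|J^\eps|^2\dd\mu^\eps$ for continuous compactly supported $\varphi\ge0$, see \cite[Sec.~2.6]{AFP}. The constraint $J\cdot\nu=0$ is linear and passes to the limit.

Moreover, for every $T$, $\chi^\eps$ is bounded in $L^1(0,T;BV)$ and $\partial_t\chi^\eps$ is bounded in $L^1(0,T;(C^1)^*)$. By \cite[Cor.~4]{Sim} we may assume that $\chi^\eps\to\chi$ in $L^1_{\rm loc}$.

From \eqref{timevar} we get
\[
\int\varphi|J|^2\dd\mu-\int\varphi'\dd\mu\le\varphi(0)P(E_0)\qquad\text{for all nonnegative }\varphi\in C^1_c([0,\infty)).
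\]
Choosing $\varphi$ nonincreasing, with $\varphi'(0)=-1$ and $\varphi(0)$ small, shows that $\mu$ does not charge $\{t=0\}$. On $(0,\infty)$ the time marginal of $\mu$ has a nonpositive derivative, so it is a function. Thus $\mu=\mu_t\dd t$, and the inequality above is (V2).

The time integrated forms of (V1) and (V3), including the initial condition, are linear and pass to the limit. So does (V4), by Lemma \ref{l:space}. By (V3), $\chi$ has a weakly continuous representative with $\chi_0=\chi_{E_0}$. It is bounded in $BV$ by (V1) and (V2), hence continuous in $L^1$. \qed

\section{The relative energy inequality}\label{s:rel}

In this section a smooth solution on $[0,T]$ is fixed, and the constants depend on it.

\subsection{A potential for the smooth flow}
Let $\sfs(t,\cdot)$ be the signed distance from $\bar\Sigma_t$, negative in $\bar E_t$. Take $r_0>0$ so small that $\sfs$ is smooth on $\{|\sfs|\le r_0\}$ and that this set is a disjoint union of tubes around the components of $\bar\Sigma_t$. Fix an even function $\eta\in C_c^\infty(-r_0,r_0)$ with $\eta(0)=1$, $\eta''(0)<0$, and $0\le\eta<1$ away from $0$. Define the smooth fields
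\[
z:=\int_0^{\sfs}\eta,\qquad \xi:=\nabla z=\eta(\sfs)\nabla\sfs,\qquad q:=\nabla\Delta z .
\]
The function $z$ has the sign of $\sfs$, and
\begin{equation}\label{zprop}
c|\sfs|\le|z|\le|\sfs|,\qquad cz^2\le1-|\xi|^2\le Cz^2,\qquad \xi=\bar\nu\ \text{ and }\ \Delta z=\bar H\ \text{ on }\bar\Sigma_t .
\end{equation}

\begin{lemma}\label{l:cal}
There exist a potential $\Omega$ and a smooth function $\lambda\ge0$ on $[0,T]\times\T$ such that $\Omega\bar\nu=-\nabla_{\bar\Sigma}\bar H$ on $\bar\Sigma_t$ and, a dot denoting the derivative $\partial_t+B\cdot\nabla$,
\begin{gather}
|\Omega-(\xi\otimes q-q\otimes\xi)|\le C|z|,\label{cal1}\\
|\dot z|\le C|z|,\qquad |\xi\cdot\dot\xi|\le Cz^2,\qquad |\dot\xi+DB^\top\xi-\lambda\xi|\le C|z| .\label{cal2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Omega_0:=\xi\otimes q-q\otimes\xi$ and $B_0:=\dive\Omega_0$. On $\bar\Sigma_t$ we have $\Omega_0\bar\nu=-\nabla_{\bar\Sigma}\bar H$. By \eqref{pot3}, $B_0\cdot\bar\nu=\Delta_{\bar\Sigma}\bar H$ is the normal velocity. On each component $\Gamma$ of $\bar\Sigma_t$, therefore,
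\[
\lambda_\Gamma(t):=-\frac1{\Haus(\Gamma)}\int_\Gamma\dive_\Gamma B_0\dd\Haus=\frac1{\Haus(\Gamma)}\int_\Gamma|\nabla_\Gamma\bar H|^2\dd\Haus\ge0 .
\]
Let $f$ be the solution with zero mean of $\Delta_\Gamma f=-\lambda_\Gamma-\dive_\Gamma B_0$. It is smooth in space and time. Let $Z$ be a smooth extension of the fields $\nabla_\Gamma f$, and set
\[
\Omega:=\Omega_0+z\,(Z\otimes\xi-\xi\otimes Z),\qquad \lambda:=\lambda_\Gamma(t)\,\eta(\sfs)\ \text{ in the tube around }\Gamma,\qquad\lambda:=0\ \text{ elsewhere}.
\]
Then \eqref{cal1} holds. On $\Gamma$ we have $\Omega=\Omega_0$ and $B=B_0+\nabla_\Gamma f$. So $B\cdot\bar\nu$ is still the normal velocity, and $\bar\nu\cdot DB\,\bar\nu=-\dive_\Gamma B=\lambda_\Gamma$.

It follows that $\dot\sfs$ and $\dot z$ vanish on $\bar\Sigma_t$. This gives the first bound in \eqref{cal2}, and also the second, since $\xi\cdot\dot\xi=\eta(\sfs)\eta'(\sfs)\dot\sfs$. Finally, $\dot\xi+DB^\top\xi=\nabla\dot z$ is normal to $\Gamma$, with normal component $\bar\nu\cdot DB\,\bar\nu=\lambda_\Gamma$. Thus $\dot\xi+DB^\top\xi-\lambda\xi$ vanishes on $\bar\Sigma_t$.
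\end{proof}

From now on $\Omega$, $B$, and $\lambda$ are those of Lemma \ref{l:cal}.

\subsection{The stability estimate}
We treat two settings at once.
\begin{itemize}
\item For a weak solution of \eqref{ch}, the fields $a,b,v$ are given by \eqref{ab}, and $\la\cdot\ra$ is the integral over $\T$.
\item For a varifold solution, $a:=\nu$, $b:=1$, $v:=\chi$, and $\la\cdot\ra$ is the integral with respect to $\mu_t$.
\end{itemize}
In both, $0\le v\le1$ and
\begin{equation}\label{H0}
\int v\dive Y=\la b\,a\cdot Y\ra\qquad\text{for all }Y\in C^1(\T;\R^d).
\end{equation}
Here and below, statements at a fixed time hold for all $t$ in the first setting and for a.a.\ $t$ in the second. We define
\begin{equation}\label{edef}
r:=a-b\xi,\qquad \sfe:=\tfrac12(|a|^2+b^2)-b\,a\cdot\xi=\tfrac12|r|^2+\tfrac12b^2(1-|\xi|^2),
\end{equation}
so that $|r|^2+b^2z^2\le C\sfe$ by \eqref{zprop}. The \emph{relative energy} and the \emph{volume error} are
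\[
\calE(t):=\la\sfe\ra=\tfrac12\la|a|^2+b^2\ra-\int v\,\Delta z,\qquad \calV(t):=\int(v-\bar\chi)z=\int|v-\bar\chi|\,|z| .
\]
Since the set $\{|z|\le\tau\}$ has measure at most $C\tau$, we have $\|v-\bar\chi\|_{L^1}\le C\tau+\calV/\tau$ for all $\tau>0$. Hence
\begin{equation}\label{L1}
\|v-\bar\chi\|_{L^1}^2\le C\calV .
\end{equation}

\begin{proposition}\label{p:rel}
Suppose that there are numbers $\mathsf E_0,\omega,C_1\ge0$ such that, for $t\in[0,T]$ and all $\zeta\in C^1([0,T]\times\T)$,
\begin{gather}
\tfrac12\la|a|^2+b^2\ra(t)+\int_0^t\la|J|^2\ra\le\mathsf E_0,\tag{H1}\label{H1}\\
\Big|\Big[\int v\zeta\Big]_0^t-\int_0^t\Big(\int v\,\partial_t\zeta+\la bJ\cdot\nabla\zeta\ra\Big)\Big|\le\omega\|\zeta\|_{C^1},\tag{H2}\label{H2}\\
\Big|\int_0^t\la\zeta\,J\cdot a\ra\Big|\le\omega\|\zeta\|_{C^1},\tag{H3}\label{H3}\\
\Big|\int_0^t\la J\cdot\Omega a-a\cdot DB\,a\ra\Big|\le\omega,\tag{H4}\label{H4}\\
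-\int_0^t\la\lambda\,a\cdot r\ra\le C_1\int_0^t\calE+\omega .\tag{H5}\label{H5}
\end{gather}
Then, with $C$ depending only on the smooth solution and on $C_1$,
\begin{equation}\label{stab}
\calE(t)+\calV(t)+\int_0^t\la|J-\Omega a|^2\ra\le C\big(|\mathsf E_0-P(\bar E_0)|+\|v(0)-\bar\chi_0\|_{L^1}+\omega\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathsf d_0$ be the sum in brackets on the right of \eqref{stab}.

\smallskip\noindent\emph{Step 1: the relative energy.}
We use \eqref{H1}, \eqref{H2} with $\zeta=\Delta z$, and \eqref{H0} with $Y=\partial_t\xi$. Since $\int\bar\chi_0\Delta z(0)=P(\bar E_0)$, we get
\[
\calE(t)\le C\mathsf d_0-\int_0^t\la|J|^2+bJ\cdot q+b\,a\cdot\partial_t\xi\ra .
\]
Next, $\dive(\Omega q)=-B\cdot q$ and $\dive(D\xi\,B-DB\,\xi)=B\cdot q$, by \eqref{pot1}. Applying \eqref{H0} to the sum of these two fields gives
\begin{equation}\label{null}
\la b\,q\cdot\Omega a-b\,a\cdot(D\xi\,B-DB\,\xi)\ra=0 .
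\end{equation}
To the right-hand side of the estimate for $\calE(t)$ we add the time integral of \eqref{null}, the integral in \eqref{H4}, and the integral in \eqref{H3} with $\zeta=q\cdot\xi$. This costs at most $C\omega$, so that
\begin{equation}\label{QR}
\calE(t)\le C\mathsf d_0-\int_0^t\la Q+R\ra,
\end{equation}
where
\[
Q:=|J|^2+bJ\cdot q-J\cdot\Omega a-b\,q\cdot\Omega a-(q\cdot\xi)J\cdot a,\qquad R:=b\,a\cdot\dot\xi+a\cdot DB\,r .
\]
As $a\cdot\Omega a=0$, the first term factorizes:
\[
Q=(J-\Omega a+p)\cdot(J-\Omega a),\qquad p:=bq-(q\cdot\xi)a+\Omega a .
\]
We insert $a=b\xi+r$ and use \eqref{cal1}, which gives $\Omega\xi=(q\cdot\xi)\xi-|\xi|^2q+O(|z|)$. We find
\[
p=b(1-|\xi|^2)q+O(|r|+b|z|),\qquad\text{whence}\qquad Q\ge\tfrac12|J-\Omega a|^2-C\sfe .
\]
For the second term, $a=b\xi+r$ and \eqref{cal2} give
\[
R=b^2\,\xi\cdot\dot\xi+r\cdot DB\,r+b\,r\cdot(\dot\xi+DB^\top\xi)\ge\lambda\,b\,\xi\cdot r-C\sfe\ge\lambda\,a\cdot r-C\sfe .
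\]
By \eqref{QR} and \eqref{H5},
\[
\calE(t)+\tfrac12\int_0^t\la|J-\Omega a|^2\ra\le C\mathsf d_0+C\int_0^t\calE .
\]
The function $\calE$ is bounded by $2\mathsf E_0$, so Gronwall's lemma applies and bounds the left-hand side by $C\mathsf d_0$.

\smallskip\noindent\emph{Step 2: the volume error.}
Since $z=0$ on $\bar\Sigma_t$, we have $\frac{\dd}{\dd t}\int\bar\chi z=\int\bar\chi\,\partial_tz$ and $\int\bar\chi\,B\cdot\nabla z=0$. By \eqref{pot1} and \eqref{H0}, $\int v\,B\cdot\nabla z=\la b\,\xi\cdot\Omega a\ra$. Thus \eqref{H2} with $\zeta=z$ yields
\[
\calV(t)\le C\mathsf d_0+\int_0^t\Big(\int(v-\bar\chi)\dot z+\la b\,\xi\cdot(J-\Omega a)\ra\Big).
\]
The first term in the integral is at most $C\calV$, by \eqref{cal2}. In the second,
\[
b\,\xi\cdot(J-\Omega a)=J\cdot a-r\cdot(J-\Omega a)\le J\cdot a+\sfe+\tfrac12|J-\Omega a|^2 .
\]
By \eqref{H3} and Step 1, $\calV(t)\le C\mathsf d_0+C\int_0^t\calV$, and Gronwall's lemma concludes the proof.
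\end{proof}

\subsection{Proof of Theorem \ref{th:ws}}
A varifold solution satisfies \eqref{H1}--\eqref{H4} with $\mathsf E_0=P(E_0)$ and $\omega=0$. Since $\lambda\ge0$ and $a\cdot r=1-\nu\cdot\xi\ge0$, it satisfies \eqref{H5} with $C_1=0$. The stability estimate follows from \eqref{stab}, \eqref{L1}, and the continuity of $\chi$.

If $E_0=\bar E_0$, then $\chi=\bar\chi$, and $\calE=0$ for a.a.\ $t$. So $\mu_t$ is concentrated on $\{\nu=\xi(x)\}=\{x\in\bar\Sigma_t,\ \nu=\bar\nu(x)\}$, and its density is $1$ by (V1). Moreover, \eqref{stab} gives $J=\Omega\bar\nu=-\nabla_{\bar\Sigma}\bar H$. The last assertion follows from Theorem \ref{th:wed}. \qed

\section{Passage to the limit as $\delta\downarrow0$ and proof of Theorem \ref{th:ch}}\label{s:ch}

Let $(u,J)$ be as in Theorem \ref{th:ch}. We have to verify \eqref{H1}--\eqref{H5}. The constants may now depend also on $W$ and $\Lambda$.

As $S\le0$, the energy inequality and \eqref{elemlog} give
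\[
\phi_\delta(u(t))+\int_0^t\|J\|^2\le\phi_\delta(u_0)+C\kappa\big(1+\phi_\delta(u(t))\big).
\]
For small $\kappa_0$ this implies, for all $t$,
\begin{equation}\label{en}
\phi_\delta(u(t))+\int_0^t\|J\|^2\le\mathsf E_0:=\phi_\delta(u_0)+C\kappa\le C .
\end{equation}
In particular $\int W(u)\le C\delta$. By \eqref{elem} and H\"older's inequality,
\begin{equation}\label{small}
\|u-v\|_{L^1}=\int|g(u)|\le C\sqrt\delta,\qquad |g(u)|\le C\sqrt\delta\,b,\qquad \int\big(|h(u)|+|\Xi(u)|\big)\le C\delta^{2/5}.
\end{equation}

\subsection{Calculus with the chemical potential}
Fix a time at which $u\in H^2$, $J\in L^2$, and \eqref{flux} holds. Let $O:=\{0<u<1\}$. Almost everywhere outside $O$ we have $a=0$, $b=0$, and $\Delta u=0$, so all the integrals below may be taken over $O$. By Lemma \ref{l:LV}, $\nabla u\in L^4$ and $|\nabla u|^2/\rho\in L^2(O)$. Consequently,
\begin{equation}\label{integ}
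\frac{|\nabla u|^2}\rho,\quad \frac{|\nabla u|^3}\rho,\quad (1+|\log\rho|)|\nabla u|\quad\text{are integrable on }O;
\end{equation}
for the last one use $2(1+|\log\rho|)|\nabla u|\le\rho(1+|\log\rho|)^2+|\nabla u|^2/\rho$. On $O$ we \emph{define}
\[
w:=-\delta\Delta u+F'(u)/\delta,\qquad \nabla w:=-J/b .
\]
The next lemma justifies this notation. We fix cut-off functions $\gamma_n\in C_c^\infty(0,1)$ with $0\le\gamma_n\le1$, $\gamma_n=1$ on $[1/n,1-1/n]$, and $|\gamma_n'|\le C/\rho$.

\begin{lemma}\label{l:calc}
\begin{enumerate}[\rm(i)]
\item If $Y\in H^1\cap L^4$ vanishes outside $\{1/n\le u\le1-1/n\}$ for some $n$, then
\begin{equation}\label{dag}
\int_O\nabla w\cdot Y=\delta\int\Delta u\,\dive Y+\frac1\delta\int_O F''(u)\nabla u\cdot Y .
\end{equation}
\item Let $f\in C^1(\R)$ be bounded with bounded derivative. Let $Y$ be a polynomial of degree at most two in $\nabla u$, whose coefficients are vector valued $C^1$ functions of $(x,u)\in\T\times(0,1)$, and let $\dive Y$ be computed on $O$ by the chain rule. If $f(w)\dive Y$, $|\nabla w||Y|$, and $|Y||\nabla u|/\rho$ are integrable on $O$, then
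\begin{equation}\label{ibp}
\int_Of(w)\dive Y=-\int_Of'(w)\nabla w\cdot Y .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $b^2\in W^{1,4}\cap L^\infty$, identity \eqref{flux} extends by density to test fields in $H^1\cap L^4$. Testing it with $Y/b^2$ gives \eqref{dag}.

Let $\gamma\in C_c^\infty(0,1)$. By \eqref{dag} with $\gamma(u)Z$, $Z$ smooth, we have $\int\gamma(u)\nabla w\cdot Z=-\int w\dive(\gamma(u)Z)$. That is, $\gamma(u)w\in W^{1,4/3}$, with gradient $\gamma'(u)w\nabla u+\gamma(u)\nabla w$. Now choose $\gamma=1$ near the support of $\gamma_n$. The chain rule shows that $\gamma_n(u)f(w)=\gamma_n(u)f(\gamma(u)w)$ has gradient
\[
\gamma_n'(u)f(w)\nabla u+\gamma_n(u)f'(w)\nabla w\in L^2 .
\]
So $\gamma_n(u)f(w)\in H^1\cap L^\infty$. On the other hand $\gamma(u)Y\in L^2\cap W^{1,4/3}$. We can therefore integrate by parts:
\[
\int_O\Big(\gamma_n(u)f(w)\dive Y+\gamma_n(u)f'(w)\nabla w\cdot Y+\gamma_n'(u)f(w)\nabla u\cdot Y\Big)=0 .
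\]
As $n\to\infty$, dominated convergence gives \eqref{ibp}.
\end{proof}

\subsection{Approximate identities}

\begin{lemma}\label{l:approx}
Conditions \eqref{H2}, \eqref{H3}, and \eqref{H4} hold with $\omega=C\sqrt\delta$. Moreover,
\begin{equation}\label{Abound}
\int_0^TA(t)^2\dd t\le C,\qquad\text{where}\quad A^2:=\int_O\frac{|a|^4}{b^2}.
\end{equation}
\end{lemma}

\begin{proof}
$\vartriangleright$ \eqref{H2}: The identity is exact with $u$ in place of $v$. Use \eqref{small}.

\smallskip\noindent
$\vartriangleright$ \eqref{H4}: We apply \eqref{dag} to
\[
Y:=\gamma_n(u)\big(g(u)B-\Omega\nabla\psi(u)\big)=\gamma_n(u)\big(g(u)B+b\,\Omega a\big).
\]
By \eqref{pot1} and $\nabla u\cdot\Omega\nabla u=0$, we have $\dive Y=(\gamma_n+g\gamma_n')(u)\,B\cdot\nabla u$. This converges to $B\cdot\nabla u$ in $L^2$, because $g\gamma_n'$ is uniformly bounded and tends to $0$ pointwise. The last integral in \eqref{dag} vanishes, as its integrand is the derivative of a function of $u$ along the divergence-free field $B$. In the limit,
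\[
-\int_O J\cdot\Big(\Omega a+\frac{g(u)}bB\Big)=\delta\int\Delta u\,B\cdot\nabla u=-\int a\cdot DB\,a .
\]
Now \eqref{H4} follows from \eqref{small} and \eqref{en}.

\smallskip\noindent
$\vartriangleright$ \eqref{H3}: Since $u\in L^2(0,T;H^1)$ and $\partial_tu\in L^2(0,T;H^{-1})$, the standard chain rule gives, for $G\in C^2([0,1])$,
\begin{equation}\label{chain}
\Big[\int G(u)\zeta\Big]_0^t=\int_0^t\!\!\int\Big(G(u)\partial_t\zeta+G'(u)\,bJ\cdot\nabla\zeta+\zeta\,G''(u)\,bJ\cdot\nabla u\Big).
\end{equation}
Choose $G''=\gamma_n/\sqrt{2W}$, with $G(\frac12)=G'(\frac12)=0$. Then $|G|\le C$ and $\delta|G'|b\le\sqrt\delta\,|h|\le C\sqrt\delta$, while $\delta\,G''(u)\,b\nabla u=-\gamma_n(u)a$. We multiply \eqref{chain} by $\delta$ and let $n\to\infty$.

\smallskip\noindent
$\vartriangleright$ \eqref{Abound}: This rests on the entropy estimate of \cite{EG}, which we derive for our class of solutions. In \eqref{chain} choose $\zeta=1$ and $G''=\gamma_n/(2W)$, with $G(\frac12)=G'(\frac12)=0$, so that $0\le G\le\Phi$. Then
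\[
\int_0^T\!\!\int_O\gamma_n(u)\nabla w\cdot\nabla u\le\delta\int\Phi(u_0).
\]
By \eqref{dag} with $Y=\gamma_n(u)\nabla u$, and since $F''\ge-C$,
\[
\int_0^T\!\!\int\Delta u\,\big(\gamma_n(u)\Delta u+\gamma_n'(u)|\nabla u|^2\big)\le\int\Phi(u_0)+\frac C{\delta^3}\int_0^T\|a\|^2 .
\]
The term with $\gamma_n'$ tends to $0$ by Lemma \ref{l:LV} and dominated convergence. Hence $\delta^3\int_0^T\|\Delta u\|^2\le C$, by \eqref{data} and \eqref{en}. Finally, $A^2=\delta^3\int_O|\nabla u|^4/(2W(u))\le C\delta^3\|\Delta u\|^2$, again by Lemma \ref{l:LV}.
\end{proof}

\subsection{A one-sided equipartition estimate}
It remains to prove \eqref{H5}. This is where the sign of $\lambda$ is essential.

\begin{proposition}\label{p:equi}
If $\kappa_0$ is small enough, then for a.a.\ $t\in(0,T)$
\begin{equation}\label{equi}
-\int\lambda\,a\cdot r\le C\calE+C(\delta^{1/5}+\kappa)N,\qquad\text{where}\quad N:=1+\|J\|^2+A^2 .
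\end{equation}
\end{proposition}

\begin{proof}
Let $L:=\delta^{-1/5}$. Fix a smooth $\beta:\R\to[0,1]$ with $\beta=1$ on $[-L,L]$, $\beta=0$ outside $[-2L,2L]$, and $|\beta'|\le C/L$. Put $\alpha:=1-\beta$. We write $\alpha,\beta$ for $\alpha(w),\beta(w)$, and omit the argument $u$ of the functions in \eqref{aux}. In each use of \eqref{ibp} below, the required integrability follows from \eqref{elem}, \eqref{integ}, and the estimate displayed at that point.

\smallskip\noindent\emph{Step 1: large chemical potential.}
The stress tensor
\[
\mathsf T:=\Big(\frac12|a|^2+\frac1\delta F(u)\Big)\mathrm{Id}-a\otimes a
\]
satisfies $\dive(\mathsf T\xi)=w\,\xi\cdot\nabla u+\mathsf T:D\xi$ on $O$. By \eqref{elemlog}, $|\mathsf T|\le C(|a|^2+b^2+b)$. We apply \eqref{ibp} with $Y=\mathsf T\xi$ and $f(w)=\alpha(w)/w$. Since $|f|\le1/L$ and $|f'|\le C/L^2$,
\[
\Big|\int_O\alpha\,\xi\cdot\nabla u\Big|\le\frac CL\int_O|\mathsf T|+\frac C{L^2}\int_O\Big(\frac{|a|^2}b+b+1\Big)|J|\le\frac CLN .
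\]
Next we apply \eqref{ibp} with $Y=g\,\xi$ and $f=\alpha$. By \eqref{small},
\[
\Big|\int_O\alpha\,\xi\cdot\nabla g(u)\Big|\le C\int|g|+\frac CL\int_O\frac{|g|}b|J|\le C\sqrt\delta\,N .
\]
As $b\,a=-\nabla u+\nabla g(u)$, the two estimates give $|\int_O\alpha\,b\,a\cdot\xi|\le C\delta^{1/5}N$. Therefore, by \eqref{edef},
\begin{equation}\label{high}
\int_O\lambda\alpha\,|a\cdot r|\le C\int_O\alpha\,(|a|^2+b^2)=2C\int_O\alpha\,(\sfe+b\,a\cdot\xi)\le C\calE+C\delta^{1/5}N .
\end{equation}

\smallskip\noindent\emph{Step 2: moderate chemical potential.}
Consider the field $\sqrt\delta\,h\,r=-\delta h\nabla u-\Xi\,\xi$. By \eqref{auxder} and $\delta\Delta u=F'(u)/\delta-w$, we have on $O$
\begin{align}
\dive(\delta h\nabla u)&=(1+K)|a|^2+Kb^2+\frac\theta\delta hS'-hw,\notag\\
\xi\cdot\nabla\Xi(u)&=-(1+2K)\,b\,a\cdot\xi .\label{Xi}
\end{align}
In the sum of these two lines, the terms containing $K$ add up to $2K\sfe$. Hence
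\[
\dive\big(\sqrt\delta\,h\,r\big)=-a\cdot r-2K\sfe-\frac\theta\delta hS'+hw-\Xi\,\Delta z .
\]
We apply \eqref{ibp} with $Y=\lambda\sqrt\delta\,h\,r$ and $f=\beta$. Using $\sqrt\delta\,h/b=\delta\ell$, we obtain
\begin{equation}\label{low}
-\int_O\lambda\beta\,a\cdot r\le\int_O\lambda\beta\Big(2K\sfe+\frac\theta\delta hS'\Big)+C\Big(L\int|h|+\int|\Xi|+\sqrt\delta\,\|r\|+\delta\int_O|\ell||r||J|\Big).
\end{equation}
By \eqref{elem}, $\ell^2b$ and $\ell b$ are bounded by $C/\sqrt\delta$. So
\[
\int_O\ell^2|r|^2\le2\int_O\ell^2b^2+2\int_O\ell^2b\,\frac{|a|^2}b\le\frac C\delta(1+A),
\]
and the last term in \eqref{low} is at most $C\sqrt\delta\,N$. By \eqref{small} and \eqref{en}, the whole last bracket in \eqref{low} is at most $C\delta^{1/5}N$.

If $\theta=0$, the first integral on the right of \eqref{low} is at most $C\calE$, because $K\le C$ and $\lambda\beta\sfe\ge0$. Note that $K$ is unbounded from below, so this would fail if $\lambda$ changed sign. Together with \eqref{high}, this proves \eqref{equi} for $\theta=0$.

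\smallskip\noindent\emph{Step 3: positive temperature.}
Let $\theta>0$, so that $K\le0$. We use \eqref{elemlog} and $b^2\le2\sfe+2b\,a\cdot\xi$. With the constant $C$ of \eqref{elemlog}, and if $C\kappa_0\le1$,
\[
2K\sfe+\frac\theta\delta hS'\le-2|K|\sfe+C\kappa\big(2|K|\sfe+2|K|\,b\,a\cdot\xi+1\big)\le C\kappa\big(\xi\cdot\nabla\Xi(u)+b\,a\cdot\xi+1\big),
\]
where the last step uses \eqref{Xi}. By \eqref{ibp} with $Y=\lambda\,\Xi\,\xi$ and $f=\beta$, and since $|\Xi|/b=\sqrt\delta\,|h|$,
\[
\Big|\int_O\lambda\beta\,\xi\cdot\nabla\Xi(u)\Big|\le C\int|\Xi|+C\sqrt\delta\,\|J\|\le CN .
\]
Also $\int b|a|\le C$. Thus the first integral on the right of \eqref{low} is at most $C\kappa N$, and \eqref{equi} follows from \eqref{high} and \eqref{low}.
\end{proof}

\subsection{Proof of Theorem \ref{th:ch}}
By \eqref{en} and \eqref{Abound}, $\int_0^TN\dd t\le C$. Hence \eqref{en}, Lemma \ref{l:approx}, and Proposition \ref{p:equi} show that \eqref{H1}--\eqref{H5} hold with $\omega=C(\delta^{1/5}+\kappa)$ and $C_1\le C$. In view of \eqref{small}, Proposition \ref{p:rel} bounds
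\[
\calE(t)+\calV(t)+\int_0^t\|J-\Omega a\|^2
\]
by the right-hand side of \eqref{rate}. The estimate for $\|u(t)-\bar\chi_t\|_{L^1}$ follows from \eqref{L1} and \eqref{small}. The estimate for the energy follows from
\[
\phi_\delta(u(t))-P(\bar E_t)=\calE(t)+\int(v-\bar\chi_t)\Delta z
\]
and $\calE\le C$.

Finally, suppose that the right-hand side of \eqref{rate} tends to $0$. Since $\|b\|\le C$, the difference $bJ-b\,\Omega a$ tends to $0$ in $L^1((0,T)\times\T)$. The fields $b\,\Omega a=-\Omega\nabla v$ are bounded in $L^1$, and they converge weakly$^*$ to
\[
-\Omega\nabla\bar\chi=\Omega\bar\nu\,\Haus\llcorner\bar\Sigma_t\dd t=-\nabla_{\bar\Sigma}\bar H\,\Haus\llcorner\bar\Sigma_t\dd t .
\]
This concludes the proof. \qed

\end{document}
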